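\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Theorem C}
\newtheorem*{Intcor}{Corollary}
\newtheorem*{localtheo}{Pseudo-localization at $N$ frequencies}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Noncommutative multipliers of bounded $s$-variation]
{Multi-frequency pseudo-localization and \\ noncommutative multipliers of bounded $s$-variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

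\section*{Introduction}

A function of bounded variation on the line is a Fourier multiplier on $L_p$ for all $1<p<\infty$. Hirschman \cite{Hi} showed that bounded $s$-variation is enough when $|1/p-1/2|<1/(2s)$. Three decades later Coifman, Rubio de Francia and Semmes \cite{CRS} doubled this range, and they needed the variation to be controlled only on dyadic intervals. Their proof rests on Rubio de Francia's square function inequality for arbitrary intervals \cite{RdF}.

For functions with values in a noncommutative $L_p$ space, the theory has stayed at Hirschman's range. The case $s=1$ is due to Bourgain \cite{Bo}, but the square function inequality is not available in this setting, see the survey \cite{P2}. The same gap appears for Toeplitz Schur multipliers on Schatten classes.

In this paper we find the correct ranges, up to their endpoints. If the $s$-variation is finite on the whole line, the full scalar range holds in every noncommutative $L_p$ space, and for $s<2$ there is a weak type $(1,1)$ inequality. If it is only bounded on dyadic intervals, Hirschman's range cannot be enlarged. The positive results come from Parcet's method \cite{P1}: a Calder\'on-Zygmund decomposition built from Cuculescu's projections, together with an $L_2$ localization principle which makes up for the missing $L_1$ estimates. We adapt both tools to operators that are singular at many frequencies.

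\medskip\noindent\textbf{1. Terminology.} Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. We work in $\A=L_\infty(\R^n)\bar\otimes\M$ with the trace $\varphi(f)=\int\tau(f(x))\,dx$, so that $L_p(\A)=L_p(\R^n;L_p(\M))$ for $p<\infty$. When $\M=\mathcal B(\ell_2)$, the space $L_p(\M)$ is the Schatten class $S_p$. A bounded symbol $m:\R^n\to\C$ defines an operator on $L_2(\A)$ by $\widehat{T_mf}=m\widehat f$.

We write $\Q_k$ for the half-open dyadic cubes of side $2^{-k}$. Given a cube $Q$, its side is $\ell(Q)$, its center is $c_Q$, its dyadic parent is $\widehat Q$, and $\delta Q$ is its concentric dilate. The average of $f$ over $Q$ is $f_Q$. The constant in $\lesssim$ depends only on $n$ and on the parameters shown as subscripts. It never depends on $\M$, so our $L_p$ estimates are complete bounds.

\medskip\noindent\textbf{2. Statement of the problem.} For $1\le s<\infty$ and an interval $J$, set
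$$\|m\|_{V_s(J)}=\sup_J|m|+\sup_{t_0<\dots<t_r\in J}\Big(\sum_i|m(t_{i+1})-m(t_i)|^s\Big)^{1/s}.$$
Let $\D$ be the family of intervals $\pm[2^k,2^{k+1})$ and put $\|m\|_{V_s(\D)}=\sup_{J\in\D}\|m\|_{V_s(J)}$. Then $V_s(\R)\subset V_s(\D)$. We ask, for each of these two classes, for which $1<p<\infty$ all of its symbols are bounded on $L_p(\A)$ for every $\M$.

Interpolation between Bourgain's theorem and Plancherel's theorem gives, for both classes, the sufficient condition
\begin{equation}\tag{H}\label{H}
\Big|\frac1p-\frac12\Big|<\frac1{2s}.
\end{equation}
There is a substantial vector-valued literature on the question. Hyt\"onen and Potapov \cite{HP} extended \cite{CRS} to Banach spaces which satisfy Rubio de Francia's inequality. Banach function spaces are treated in \cite{PSX,ALV}, and Deng, Lorist and Veraar \cite{DLV} recently gave conditions in terms of type and cotype. Special families of intervals are studied in \cite{HTY,PSX,CH}, and the case $s=1$ for non-Toeplitz Schur multipliers in \cite{CLM}. To our knowledge, none of these results goes beyond \eqref{H} on $L_p(\A)$ for either class. For $s=2$ this means $4/3<p<4$, whereas the scalar theorem covers every $1<p<\infty$.

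\medskip\noindent\textbf{3. Calder\'on-Zygmund decomposition.} The problem reduces to the norm of a step symbol with $N$ jumps. The noncommutative weak type theorems of \cite{P1,CCP}, and their recent refinements \cite{HWWX,Ti}, concern a single singularity. Applying them to each jump costs a factor $N$, which leads back to \eqref{H}. We need $\sqrt N$.

For scalar functions, Nazarov, Oberlin and Thiele \cite{NOT} obtained bounds of order $\sqrt N$ by subtracting from each bad function its projection onto $N$ exponentials, see also \cite{Be}. This projection lives on the triple of the cube, so the tripled cubes must have bounded overlap. Cuculescu's projections \cite{Cu} have no such property. We modify his construction so that, at each generation, a stopped projection is also stopped on the neighboring cubes. The result is a noncommutative Whitney decomposition: a family of projections $\rho_Q\in\M$ such that the $\rho_Q1_{3Q}$ split into $3^{n+1}$ orthogonal families. We have not seen this construction elsewhere.

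\medskip\noindent\textbf{4. Main weak type inequality.} Let $\kappa=[n/2]+1$. Given a set $\Theta\subset\R^n$ of $N\ge1$ points, we consider symbols $m\in C^\kappa(\R^n\setminus\Theta)$ such that
\begin{equation}\tag{M}\label{M}
|\partial^\alpha m(\xi)|\le\dist(\xi,\Theta)^{-|\alpha|}\qquad\text{for }|\alpha|\le\kappa.
\end{equation}
The points of $\Theta$ need not be separated. On the line, every step function with $|m|\le1$ and $N$ jumps satisfies \eqref{M}.

\begin{TheoA}
If $m$ satisfies \eqref{M} and $f\in L_1(\A)\cap L_2(\A)$, then
$$\sup_{\lambda>0}\lambda\,\varphi\big\{|T_mf|>\lambda\big\}\lesssim\sqrt N\,\|f\|_1.$$
Moreover, $\|T_m\|_{L_p(\A)\to L_p(\A)}\lesssim_pN^{|\frac1p-\frac12|}$ for $1<p<\infty$.
\end{TheoA}

\begin{TheoB}
Let $n=1$ and $m\in V_s(\R)$.
\begin{itemize}
\item[i)] If $1<p<\infty$ and $|1/p-1/2|<1/s$, then
$$\|T_mf\|_p\lesssim_{p,s}\|m\|_{V_s(\R)}\|f\|_p.$$
\item[ii)] If $s<2$, then
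$$\sup_{\lambda>0}\lambda\,\varphi\big\{|T_mf|>\lambda\big\}\lesssim_s\|m\|_{V_s(\R)}\|f\|_1.$$
\end{itemize}
\end{TheoB}

\begin{Intcor}
Let $m\in V_s(\R)$ and let $(x_i)$, $(y_j)$ be real sequences. The Schur multiplier $(A_{ij})\mapsto(m(x_i+y_j)A_{ij})$ is completely bounded on $S_p$ when $1<p<\infty$ and $|1/p-1/2|<1/s$. It maps $S_1$ to $S_{1,\infty}$ when $s<2$. The bounds do not depend on the sequences.
\end{Intcor}

Some comments on these statements:

\textbf{a)} The powers of $N$ in Theorem A are optimal on the line, and Theorem B i) fails for $|1/p-1/2|>1/s$. Both facts are classical and are seen already for $\M=\C$.

\textbf{b)} For $s\le2$ we obtain every $1<p<\infty$. The indicator of a half-line in the Corollary gives the triangular projection.

\textbf{c)} We do not decide what happens on the line $|1/p-1/2|=1/s$, nor the weak type inequality for $s=2$.

\medskip\noindent\textbf{5. Pseudo-localization.} Cancellation against constants does not localize $T_m$. The following scalar statement replaces it. Let $W_Q(x)=(|x-c_Q|/\ell(Q))^{2\kappa}$.

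\begin{localtheo}
Let $m$ satisfy \eqref{M} and let $Q$ be a cube. There are kernels $g_Q$ on $3Q\times Q$ and $K_Q$ on $(\R^n\setminus5Q)\times Q$ such that, for every $y\in Q$,
$$\int_{3Q}|g_Q(x,y)|^2\,dx+\int_{\R^n\setminus5Q}|K_Q(x,y)|^2\,W_Q(x)\,dx\lesssim\frac N{|Q|},$$
and with the following property. If $b\in L_2(Q)$ and $P_Qb=1_{3Q}\int_Qg_Q(\cdot,y)b(y)\,dy$, then
$$T_m(b-P_Qb)(x)=\int_QK_Q(x,y)\,b(y)\,dy\qquad\text{for a.e. }x\notin5Q.$$
\end{localtheo}

\noindent\textbf{6. Dyadic variation.} In the scalar theory $V_s(\R)$ and $V_s(\D)$ have the same range. Here they do not.

\begin{TheoC}
Let $1<p<\infty$ and $|1/p-1/2|>1/(2s)$. There is $m\in V_s(\D)$ such that $T_m$ is unbounded on $L_p(\R;S_p)$.
\end{TheoC}

Thus \eqref{H} is the exact range for $V_s(\D)$, except possibly for its endpoints. The example is built in a free group algebra and moved to matrices by Ramsey's theorem. It explains why Theorem A has to count all the jumps of the symbol, and not only those in one dyadic interval.

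\section{Noncommutative integration}

We refer to \cite{FK,PX} for the facts collected here. Write $\varphi\{|f|>\lambda\}$ for the trace of the spectral projection $\chi_{(\lambda,\infty)}(|f|)$. This quantity is unchanged when $f$ is replaced by $f^*$, and it is at most $\lambda^{-p}\|f\|_p^p$. Moreover,
$$\varphi\big\{|f_1+f_2|>\lambda_1+\lambda_2\big\}\le\varphi\big\{|f_1|>\lambda_1\big\}+\varphi\big\{|f_2|>\lambda_2\big\}.$$
For projections we have $\varphi\{|ef|>\lambda\}\le\varphi(e)$ and $\varphi(\bigvee e_i)\le\sum\varphi(e_i)$. The Riesz-Thorin and Marcinkiewicz interpolation theorems hold with their usual dependence on the endpoint norms. Since $L_q(\M)$ is a UMD space, Bourgain's theorem \cite{Bo} (see \cite[Chapter 8]{HNVW} for the line) gives
\begin{equation}\label{bourgain}
\|T_m\|_{L_q(\A)\to L_q(\A)}\lesssim_q\|m\|_{V_1(\D)}\qquad\text{for }n=1\text{ and }1<q<\infty.
\end{equation}

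Let $\mathcal S$ be the span of the functions $a1_Q$, where $Q$ is dyadic and $a\in\M_+$ has support of finite trace. It is dense in $L_1(\A)\cap L_2(\A)$. The next inequality was used in \cite{CCP} to handle off-diagonal terms.

\begin{lemma}\label{CS}
Let $f\in\mathcal S$ be positive and let $\rho,\sigma\in\M$ be projections with $\sigma f_Q\sigma\le\mu\1$. Then every scalar function $h\in L_2(Q)$ satisfies
$$\Big\|\int_Qh(y)\,\rho f(y)\sigma\,dy\Big\|_2^2\le\mu|Q|\int_Q|h(y)|^2\,\tau\big(\rho f(y)\big)\,dy.$$
\end{lemma}

\begin{proof}
Let $\M$ act on a Hilbert space $\mathcal H$. The integral equals $RC$, where $C:\mathcal H\to L_2(Q;\mathcal H)$ and $R:L_2(Q;\mathcal H)\to\mathcal H$ are given by $Cv=f^{1/2}\sigma v$ and $RF=\int_Qh\rho f^{1/2}F$. We have $\|C\|^2\le\mu|Q|$. Hence $(RC)(RC)^*\le\mu|Q|\,RR^*=\mu|Q|\int_Q|h|^2\rho f\rho$, and we take traces.
\end{proof}

\section{A multi-frequency pseudo-localization principle}

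The operator $T_m$ commutes with translations, and \eqref{M} is preserved when $m$ and $\Theta$ are dilated together. So we may assume in this section that $Q$ is the unit cube centered at $0$. We write $d(\xi)=\dist(\xi,\Theta)$.

\subsection{Two auxiliary results}

The space
$$V=\operatorname{span}\big\{x^\beta e^{2\pi i\theta\cdot x}:\ |\beta|<\kappa,\ \theta\in\Theta\big\}$$
is translation invariant and has dimension $D\lesssim N$. The first lemma is the inequality of Borwein and Erd\'elyi \cite{BE} on which \cite{NOT} relies.

\begin{lemma}\label{BE}
If $v\in V$ and $y\in Q$, then $|v(y)|^2\le D\int_{3Q}|v|^2$.
\end{lemma}

\begin{proof}
Take a basis $(u_i)$ of $V$ which is orthonormal in $L_2(Q)$. Since $\int_Q\sum|u_i|^2=D$, there is $x_0\in Q$ with $\sum|u_i(x_0)|^2\le D$. Thus $|v(x_0)|^2\le D\int_Q|v|^2$ for all $v\in V$. Apply this to $v(\cdot+y-x_0)$ and note that $Q+y-x_0\subset3Q$.
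\end{proof}

\begin{lemma}\label{sob}
Let $H$ be a smooth function whose derivatives of order less than $\kappa$ vanish on $\Theta$. Then $\|mH\|_{W^{\kappa,2}}\lesssim\|H\|_{W^{2\kappa,2}}$.
\end{lemma}

\begin{proof}
For $|\alpha|\le\kappa$ and $\xi\notin\Theta$, Leibniz's rule gives
$$|\partial^\alpha(mH)(\xi)|\lesssim\sum_{\beta\le\alpha}d(\xi)^{-|\beta|}\,|\partial^{\alpha-\beta}H(\xi)|.$$
This is enough on the set $\{d\ge1\}$. If $d(\xi)<1$, we expand $\partial^{\alpha-\beta}H$ around a nearest point of $\Theta$ and obtain
$$|\partial^\alpha(mH)(\xi)|\lesssim d(\xi)^{\kappa-|\alpha|}\sup_{B(\xi,1)}|\nabla^\kappa H|.$$
In particular $mH$ extends across $\Theta$ to a $C^{\kappa-1}$ function whose derivatives of order $\kappa-1$ are locally Lipschitz. Its weak derivatives up to order $\kappa$ are therefore the pointwise ones. As $\kappa>n/2$, Sobolev's inequality bounds the last supremum by $\|H\|_{W^{2\kappa,2}(B(\xi,2))}$. We square and integrate in $\xi$.
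\end{proof}

\subsection{Construction of the kernels}

Let $(v_i)$ be a basis of $V$ which is orthonormal in $L_2(3Q)$, and define
$$g_y(x)=g_Q(x,y)=1_{3Q}(x)\sum_iv_i(x)\overline{v_i(y)}.$$
By Lemma \ref{BE}, $\|g_y\|_2^2=\sum|v_i(y)|^2\le D$ for $y\in Q$. We also have $\int g_y\overline v=\overline{v(y)}$ for all $v\in V$. This says that $\widehat{g_y}(\xi)$ and $e^{-2\pi iy\cdot\xi}$ have the same derivatives of order less than $\kappa$ at each point of $\Theta$.

Let $\psi$ be the convolution of $1_{\{d\le2\}}$ with a fixed smooth probability density supported in the unit ball. Then $\psi=1$ on $\{d\le1\}$ and $\psi=0$ on $\{d>3\}$. Its derivatives are bounded independently of $\Theta$, and its support has measure $\lesssim N$.

\emph{Frequencies near $\Theta$.} The function
$$H_y(\xi)=\psi(\xi)e^{-2\pi iy\cdot\xi}-\widehat{g_y}(\xi)$$
satisfies the hypothesis of Lemma \ref{sob}. Since $g_y$ is supported in $3Q$, we have $\|H_y\|_{W^{2\kappa,2}}\lesssim\sqrt N$. Hence the inverse Fourier transform $F_y$ of $mH_y$ satisfies $\||x|^\kappa F_y\|_2\lesssim\sqrt N$.

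\emph{Frequencies far from $\Theta$.} The symbol $m_1=m(1-\psi)$ is bounded and belongs to $C^\kappa(\R^n)$. For $|\alpha|=\kappa$,
$$\|\partial^\alpha m_1\|_2^2\lesssim\int_{\{d\ge1\}}d(\xi)^{-2\kappa}\,d\xi\le\sum_{\theta\in\Theta}\int_{|\xi-\theta|\ge1}\frac{d\xi}{|\xi-\theta|^{2\kappa}}\lesssim N.$$
So the convolution kernel of $T_{m_1}$ agrees away from $0$ with a function $k$ such that $\||x|^\kappa k\|_2\lesssim\sqrt N$.

\emph{Conclusion.} For $b\in L_2(Q)$ we have $\psi\widehat b-\widehat{P_Qb}=\int_QH_y\,b(y)\,dy$, and therefore
$$T_m(b-P_Qb)=T_{m_1}b+\int_QF_y\,b(y)\,dy.$$
We take $K_Q(x,y)=k(x-y)+F_y(x)$. Since $|x-y|$ is comparable to $|x|$ for $x\notin5Q$ and $y\in Q$, the principle is proved. \qed

\section{Calder\'on-Zygmund decomposition}

Fix a positive $f\in\mathcal S$ and a level $\mu>0$. Choose integers $k_0<k_1$ such that $f_Q\le\mu\1$ for all $Q\in\Q_{k_0}$ and $f$ is constant on each cube of $\Q_{k_1}$. Only the generations $k_0\le k\le k_1$ will be used.

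\subsection{Cuculescu's projections with a margin}

Put $e_Q=0$ for $Q\in\Q_{k_0}$. For $Q\in\Q_k$ with $k>k_0$, define recursively
\begin{align*}
a_Q&=\bigvee\big\{e_R:\ R\in\Q_{k-1},\ Q\subset3R\big\},\\
\pi_Q&=\chi_{(\mu,\infty)}\big((\1-a_Q)f_Q(\1-a_Q)\big),\\
e_Q&=a_Q+\pi_Q.
\end{align*}
With $e_{\widehat Q}$ in place of $a_Q$, this would be Cuculescu's construction. We have $\pi_Q\le\1-a_Q$, so $e_Q$ is a projection, and $e_{\widehat Q}\le a_Q\le e_Q$. Set
$$\rho_Q=e_Q-e_{\widehat Q}\qquad\text{and}\qquad e_k=\sum_{Q\in\Q_k}e_Q1_Q.$$
Since $f$ has compact support, only finitely many $\rho_Q$ are nonzero.

\begin{lemma}\label{whitney}
The following properties hold.
\begin{itemize}
\item[i)] $(\1-e_Q)f_Q(\1-e_Q)\le\mu\1$ and $(\1-e_{\widehat Q})f_Q(\1-e_{\widehat Q})\le2^n\mu\1$.
\item[ii)] $\sum_Q|Q|\,\tau(\rho_Q)\le5^n\mu^{-1}\|f\|_1$.
\item[iii)] The cubes split into $3^{n+1}$ classes, in each of which the projections $\rho_Q1_{3Q}$ are pairwise orthogonal.
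\end{itemize}
\end{lemma}

\begin{proof}
The first inequality in i) follows from the definition of $\pi_Q$. The second follows from the first one for $\widehat Q$, because $f_Q\le2^nf_{\widehat Q}$.

We turn to ii). If $P'\subsetneq P$, then $\pi_P\le e_P\le a_{P'}$, so the projections $\pi_P1_P$ are pairwise orthogonal. Since $\mu\tau(\pi_P)\le\tau(\pi_Pf_P)$, we get
$$\mu\sum_P|P|\,\tau(\pi_P)\le\sum_P\varphi(\pi_P1_Pf)\le\|f\|_1.$$
We claim that, for $Q\in\Q_k$,
$$e_Q\le\bigvee\big\{\pi_P:\ P\in\Q_j,\ j\le k,\ Q\subset(5-4\cdot2^{j-k})P\big\}.$$
Indeed, $\pi_Q$ is the term with $j=k$. If $R\in\Q_{k-1}$ lies in $(5-8\cdot2^{j-k})P$, then $3R$ lies in $(5-4\cdot2^{j-k})P$. The claim follows by induction on $k$. Consequently $e_{k_1}\le\bigvee_P\pi_P1_{5P}$, and
$$\sum_Q|Q|\,\tau(\rho_Q)=\varphi(e_{k_1})\le5^n\sum_P|P|\,\tau(\pi_P)\le5^n\mu^{-1}\|f\|_1.$$

For iii), classify $Q=2^{-k}(z+[0,1)^n)$ by the residues of $k$ and of $z\in\Z^n$ modulo $3$. Distinct cubes of the same class and generation have disjoint triples. Suppose that $Q\in\Q_k$ and $Q'\in\Q_l$, with $l\ge k+3$ and $3Q\cap3Q'\ne\emptyset$. Then $Q'\subset4Q$. By construction, $e_Q\le e_{k+1}(x)$ for $x\in3Q$, and one more step gives $e_Q\le e_{k+2}(x)$ for $x\in4Q$. Since $l-1\ge k+2$, we obtain $\rho_Q\le e_Q\le e_{\widehat{Q'}}$. Hence $\rho_Q\rho_{Q'}=0$.
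\end{proof}

\subsection{The good and bad parts}

Put $q_k=\1-e_k$ and $r_k=q_{k-1}-q_k=\sum_{Q\in\Q_k}\rho_Q1_Q$. As in \cite{CCP}, we use the identity
$$q_{k-1}fq_{k-1}-q_kfq_k=r_kfq_{k-1}+q_kfr_k.$$
Summing over $k$ and writing $q=q_{k_1}$, we find
\begin{equation}\label{CZ}
f=qfq+B_1+B_2^*,
\end{equation}
where
$$B_1=\sum_Q\rho_Qf(\1-e_{\widehat Q})1_Q\qquad\text{and}\qquad B_2=\sum_Q\rho_Qf(\1-e_Q)1_Q.$$
By Lemma \ref{whitney} i) and the choice of $k_1$, we have $0\le qfq\le\mu\1$. Thus
\begin{equation}\label{good}
\|qfq\|_2^2\le\mu\|f\|_1.
\end{equation}

\section{Weak type estimates}

We now prove Theorem A. By density, and by splitting into four positive functions, we may assume that $f\in\mathcal S$ is positive. Given $\lambda>0$, we apply \eqref{CZ} at the level
$$\mu=\lambda/\sqrt N.$$
By \eqref{good} and Plancherel's theorem, $\lambda\varphi\{|T_m(qfq)|>\lambda\}\le\|f\|_1$. Next, $T_m(B_2^*)=(T_{\widetilde m}B_2)^*$, where $\widetilde m(\xi)=\overline{m(-\xi)}$ satisfies \eqref{M} with $-\Theta$. It is therefore enough to estimate $T_mB$ for
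$$B=\sum_Qb_Q,\qquad b_Q=\rho_Qf\sigma_Q1_Q,$$
where the $\sigma_Q\le\1-e_{\widehat Q}$ are projections.

Lemma \ref{whitney} i) gives $\sigma_Qf_Q\sigma_Q\le2^n\mu\1$ and $\int_Q\tau(\rho_Qf)\le2^n\mu|Q|\,\tau(\rho_Q)$. Apply Lemma \ref{CS} for each fixed $x$, and then Fubini's theorem. For any scalar kernel $h$ and any weight $W\ge0$ we obtain
\begin{equation}\label{key}
\int\Big\|\int_Qh(x,y)\,b_Q(y)\,dy\Big\|_2^2\,W(x)\,dx\lesssim\mu^2|Q|^2\,\tau(\rho_Q)\,\sup_{y\in Q}\int|h(x,y)|^2\,W(x)\,dx.
\end{equation}
We split $B=G+(B-G)$, where $G=\sum_QP_Qb_Q$.

\subsection{The multi-frequency correction}

Taking $h=g_Q$ and $W=1$ in \eqref{key} gives
$$\|P_Qb_Q\|_2^2\lesssim N\mu^2|Q|\,\tau(\rho_Q).$$
The left support of $P_Qb_Q$ is contained in $\rho_Q1_{3Q}$. By Lemma \ref{whitney} iii), these functions are orthogonal in $L_2(\A)$ within each class. Using Lemma \ref{whitney} ii), we get
$$\|G\|_2^2\le3^{n+1}\sum_Q\|P_Qb_Q\|_2^2\lesssim N\mu\,\|f\|_1.$$
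Therefore
\begin{equation}\label{est1}
\lambda\,\varphi\big\{|T_mG|>\lambda\big\}\le\lambda^{-1}\|G\|_2^2\lesssim\sqrt N\,\|f\|_1.
\end{equation}

\subsection{The use of pseudo-localization}

Following \cite{P1}, we dilate the projections in the Euclidean variable and set
$$\zeta=\1-\bigvee_Q\rho_Q1_{5Q}.$$
Lemma \ref{whitney} ii) gives
\begin{equation}\label{est2}
\lambda\,\varphi\big\{|(\1-\zeta)T_m(B-G)|>\lambda\big\}\le\lambda\,\varphi(\1-\zeta)\lesssim\sqrt N\,\|f\|_1.
\end{equation}
Let $E_Q=T_m(b_Q-P_Qb_Q)$. The symbol is scalar, so $E_Q=\rho_QE_Q$. This has two consequences. First, $\zeta E_Q=0$ on $5Q$. Second, $\|E_Q(x)\|_1\le\tau(\rho_Q)^{1/2}\|E_Q(x)\|_2$.

Outside $5Q$, the pseudo-localization principle represents $E_Q$ by the kernel $K_Q$, since the representation extends to $L_2(\M)$-valued functions. We have $\int_{\R^n\setminus5Q}W_Q^{-1}\lesssim|Q|$ because $2\kappa>n$. The Cauchy-Schwarz inequality and \eqref{key} now yield
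$$\|\zeta E_Q\|_1\lesssim\tau(\rho_Q)^{1/2}|Q|^{1/2}\Big(\int_{\R^n\setminus5Q}\|E_Q(x)\|_2^2\,W_Q(x)\,dx\Big)^{1/2}\lesssim\sqrt N\,\mu\,|Q|\,\tau(\rho_Q).$$
Summing over $Q$, we conclude that
\begin{equation}\label{est3}
\lambda\,\varphi\big\{|\zeta T_m(B-G)|>\lambda\big\}\le\sum_Q\|\zeta E_Q\|_1\lesssim\sqrt N\,\|f\|_1.
\end{equation}

\subsection{Conclusion}

The weak type inequality follows from \eqref{est1}, \eqref{est2} and \eqref{est3}. Since $T_m$ is a contraction on $L_2(\A)$, interpolation gives the bound $N^{1/p-1/2}$ for $1<p<2$. Duality gives the case $p>2$. This proves Theorem A. \qed

\section{Multipliers of bounded $s$-variation}

From now on $n=1$. We say that a function has at most $N$ jumps in an interval if it is locally constant there outside a set of $N$ points.

\subsection{Step functions}

The following decomposition is the one used in \cite{CRS}.

\begin{lemma}\label{steps}
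If $\|m\|_{V_s(J)}\le1$, then $m=\sum_{j\ge0}d_j$ uniformly on $J$, where $d_j$ has at most $2^{j+1}$ jumps and $|d_j|\le3\cdot2^{-j/s}$.
\end{lemma}

\begin{proof}
Let $v(t)$ be the $s$-th power of the $s$-variation of $m$ on $J\cap(-\infty,t]$. Then $0\le v\le1$, and $|m(t)-m(u)|^s\le v(t)-v(u)$ for $u<t$. The sets $\{i2^{-j}\le v<(i+1)2^{-j}\}$, $0\le i\le2^j$, are intervals which partition $J$. On each nonempty one, replace $m$ by one of its values there. The resulting function $m_j$ has at most $2^j$ jumps, and $|m-m_j|\le2^{-j/s}$. Take $d_0=m_0$ and $d_j=m_j-m_{j-1}$ for $j\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Normalize $\|m\|_{V_s(\R)}=1$. By Theorem A, the norm of $T_{d_j}$ on $L_p(\A)$ is $\lesssim_p2^{j(|1/p-1/2|-1/s)}$. These numbers are summable under the hypothesis of i).

For ii), put $\gamma=1/s-1/2>0$. The weak type constant of $T_{d_j}$ is $\lesssim2^{-\gamma j}$. Choose $\lambda_j=c_s2^{-\gamma j/2}\lambda$ with $\sum\lambda_j=\lambda/2$. The series $\sum T_{d_j}f$ converges in $L_2(\A)$, so
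$$\varphi\big\{|T_mf|>\lambda\big\}\le\sum_j\varphi\big\{|T_{d_j}f|>\lambda_j\big\}\lesssim_s\frac{\|f\|_1}{\lambda}\sum_j2^{-\gamma j/2}.\qedhere$$
\end{proof}

Let us also justify \eqref{H}. If $\|m\|_{V_s(\D)}\le1$, apply Lemma \ref{steps} on every dyadic interval. By \eqref{bourgain}, the norm of $T_{d_j}$ is $\lesssim_q2^{j-j/s}$ on $L_q(\A)$, and it is $\lesssim2^{-j/s}$ on $L_2(\A)$. Interpolating with $q$ close to $1$ or $\infty$ gives $2^{j(|1-2/p|+\varepsilon-1/s)}$ on $L_p(\A)$, for any $\varepsilon>0$. This is summable under \eqref{H}.

To see comment a), let $m=\sum_{j=1}^N\pm1_{[j,j+1)}$ and $\widehat f=1_{[1,N+1)}$. For $1<p<2$, the norm $\|f\|_p$ is of order $N^{1-1/p}$. By Khintchine's inequality, $\|T_mf\|_p\gtrsim_p\sqrt N$ for some choice of signs, while $\|m\|_{V_s(\R)}\lesssim N^{1/s}$. Duality gives the case $p>2$, and interpolation gives the optimality of the weak type bound.

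\subsection{Schur multipliers}

We need a standard form of transference, compare \cite{NR}.

\begin{lemma}\label{transf}
Let $(x_i)$, $(y_j)$ be finite real sequences, and assume that $m$ is constant near each point $x_i+y_j$. Put $S(A)=(m(x_i+y_j)A_{ij})$, where the entries $A_{ij}$ are matrices. The norm of $S$ on $S_p$ is at most that of $T_m$ on $L_p(\R;S_p)$. The same holds for the weak type $(1,1)$ constants, up to an absolute factor.
\end{lemma}

\begin{proof}
Fix a Schwartz function $\chi_0$ with compactly supported Fourier transform and $\chi_0(0)=2$. Let $\chi(t)=\chi_0(\delta t)$, and consider the diagonal unitaries $D_1(t)=(e^{2\pi ix_it})$ and $D_2(t)=(e^{2\pi iy_jt})$. For small $\delta$,
$$T_m(\chi D_1AD_2)=\chi D_1S(A)D_2.$$
Taking $L_p$ norms gives the first assertion. For the second, restrict to $\{|\chi|>1\}$, whose measure is a fixed multiple of $\|\chi\|_1$.
\end{proof}

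\begin{proof}[Proof of the Corollary]
It suffices to consider finite matrices. Choose a nondecreasing $h:\R\to\R$ which is identically equal to $x_i+y_j$ near each point $x_i+y_j$. Then $\|m\circ h\|_{V_s(\R)}\le\|m\|_{V_s(\R)}$. Apply Theorem B and Lemma \ref{transf} to $m\circ h$.
\end{proof}

\section{Negative results for dyadic variation}

Theorem C will follow from the next statement. Its symbol should be compared with the bound $N^{1/4}$ which Theorem A gives for $N$ jumps in total.

\begin{proposition}\label{example}
For every $N\ge1$ there is a symbol $|m|\le1$, with at most $N+1$ jumps in each dyadic interval, whose norm on $L_4(\R;S_4)$ is $\gtrsim\sqrt N$.
\end{proposition}

Fix $N$ and put $L=N^2$. Let $\mathbb F$ be the free group on $a_1,\dots,a_L$. For $\bj\in\{0,1,2\}^L$ we write
$$g_\bj=a_1^{j_1}\cdots a_L^{j_L}\qquad\text{and}\qquad w(\bj)=\#\{l:\ j_l=2\}.$$

\subsection{A computation in the free group algebra}

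We use normalized traces on $M_2$ and on group von Neumann algebras. Let $P,P'\in M_2$ be the projections onto the lines spanned by $(1,0)$ and $(1,1)$. Define $u_0,u_1,u_2$ by
$$u_0+u_1z+u_2z^2=(P+zP^\perp)(P'+zP'^\perp).$$
This matrix is unitary for $|z|=1$. Hence
$$\sum_ju_j^*u_j=\sum_ju_ju_j^*=\1,\qquad u_0^*u_2=0,\qquad u_0^*u_1=-u_1^*u_2.$$
Moreover $u_1^*u_2=P'P^\perp P'^\perp\ne0$. Put $\beta=2\|u_1^*u_2\|_2^2>0$. For $\theta\in\R$ consider
$$U_l=u_0\otimes1+u_1\otimes a_l+e^{i\theta}u_2\otimes a_l^2.$$
With $\eta_\bj=u_{j_1}\cdots u_{j_L}$, their product is
$$\eta^\theta=U_1\cdots U_L=\sum_\bj e^{i\theta w(\bj)}\eta_\bj\otimes g_\bj.$$
The next lemma is an instance of the familiar fact that variances add under free multiplication.

\begin{lemma}\label{free}
We have $\|\eta^\theta\|_4^4=1+\beta L\,|e^{i\theta}-1|^2$.
\end{lemma}

\begin{proof}
The relations above give $U_l^*U_l=\1+Z_l+Z_l^*$, where $Z_l=(e^{i\theta}-1)u_1^*u_2\otimes a_l$. Put $Y_l=|U_1\cdots U_l|^2-\1$ and $Y_0=0$. Then
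$$Y_l=Z_l+Z_l^*+U_l^*Y_{l-1}U_l.$$
Assume by induction that $Y_{l-1}=\sum_hy_h\otimes h$, with $h$ ranging over nontrivial words in $a_1,\dots,a_{l-1}$. The words $a_l^{-j}ha_l^k$ are pairwise distinct, and none is a power of $a_l$. So $Y_l$ is again supported on nontrivial words, and the three terms above are orthogonal. Moreover,
$$\|U_l^*Y_{l-1}U_l\|_2^2=\sum_{h,j,k}\|u_j^*y_hu_k\|_2^2=\|Y_{l-1}\|_2^2.$$
Thus $\|Y_l\|_2^2=\|Y_{l-1}\|_2^2+\beta|e^{i\theta}-1|^2$. Finally, $\|\eta^\theta\|_4^4=1+\|Y_L\|_2^2$.
\end{proof}

Given a finitely supported $c:\Z\to\R$, let
$$f_c(\theta)=\sum_{\bj}\sum_{\nu\in\Z}c(\nu+w(\bj))\,e^{-i\nu\theta}\,\eta_\bj\otimes g_\bj=\widehat c(\theta)\,\eta^\theta,$$
where $\widehat c(\theta)=\sum_kc(k)e^{-ik\theta}$. We regard $f_c$ as a function on the circle with its normalized measure. Put $\gamma_c(k)=\sum_ic(i)c(i+k)$. By Lemma \ref{free} and Parseval's identity,
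$$\|f_c\|_4^4=\sum_k\gamma_c(k)^2+\beta L\sum_k|\gamma_c(k+1)-\gamma_c(k)|^2.$$
We take $c=1_{[0,N)}$ and $c'(k)=(-1)^kc(k)$. Then $\gamma_c(k)=(N-|k|)_+$ and $\gamma_{c'}(k)=(-1)^k\gamma_c(k)$. Since $\sum\gamma_c(k)^2=(2N^3+N)/3$, we obtain
\begin{equation}\label{gap}
\|f_c\|_4^4\le(1+2\beta)N^3\qquad\text{and}\qquad\|f_{c'}\|_4^4\ge\tfrac23\beta N^5.
\end{equation}

\subsection{An action on the line}

\begin{lemma}\label{action}
The group $\mathbb F$ acts on $\R$ by increasing homeomorphisms in such a way that $\lfloor g_\bj(\nu)\rfloor=\nu+w(\bj)$ for all $\bj$ and all $\nu\in\Z$.
\end{lemma}

\begin{proof}
We define $a_L,a_{L-1},\dots,a_1$ in this order. Choose $0<b<1$ larger than the fractional parts of the finitely many points $a_{l+1}^{j_{l+1}}\cdots a_L^{j_L}(0)$. Let $a_l$ map $[0,b]$ affinely onto $[b,1]$ and $[b,1]$ affinely onto $[1,1+b]$, and extend it by $a_l(x+1)=a_l(x)+1$. Then $a_l^2(x)=x+1$, and $a_l$ preserves the integer part of each of those points. So the factor $a_l^{j_l}$ raises the integer part by one if $j_l=2$, and leaves it unchanged otherwise.
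\end{proof}

\subsection{A consequence of Ramsey's theorem}

The following lemma is known. It is a finite form of the amenability of the group of order automorphisms of $\mathbb Q$, see \cite{Pe}.

\begin{lemma}\label{ramsey}
Let $E\subset\R$ be finite and $\varepsilon>0$. There are a finite set $\Omega$ and strictly increasing maps $t_\omega:E\to\{1,2,\dots\}$, $\omega\in\Omega$, with the following property. If $\omega$ is uniformly distributed and $E_1,E_2\subset E$ have the same cardinality, then the laws of the sets $t_\omega(E_1)$ and $t_\omega(E_2)$ are at total variation distance at most $\varepsilon$.
\end{lemma}

\begin{proof}
Let $Y$ be a large integer. Consider a family $\phi=(\phi_{E_1,E_2})$, indexed by the pairs in the statement, of functions from the subsets of $\{1,\dots,Y\}$ to $[0,1]$. For a strictly increasing $t:E\to\{1,\dots,Y\}$, put
$$\Lambda(t,\phi)=\sum_{E_1,E_2}\big[\phi_{E_1,E_2}(t(E_1))-\phi_{E_1,E_2}(t(E_2))\big].$$
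Color each subset by the values of all the $\phi_{E_1,E_2}$, rounded to a fine grid which depends only on $|E|$ and $\varepsilon$. If $Y$ is large in terms of $|E|$ and $\varepsilon$, Ramsey's theorem gives a set of $|E|$ points in which the color of a subset depends only on its cardinality. Hence for each $\phi$ there is $t$ with $\Lambda(t,\phi)\le\varepsilon/2$.

By the minimax theorem, there is a probability distribution on the maps $t$ such that $\mathbb E\,\Lambda(t,\phi)\le\varepsilon/2$ for all $\phi$. The supremum of this expectation over $\phi$ is the sum of the total variation distances in question. It remains to approximate the distribution by one with rational weights.
\end{proof}

\subsection{Passing to matrices}

\begin{proof}[Proof of Proposition \ref{example}]
Let $R$ be a large integer and $I=\Z\cap[-L,R+N]$. Apply Lemma \ref{ramsey} to the set $E$ of all points $g_\bj(\nu)$ with $\nu\in I$.

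For each generator $a_l$, the sets $E'=E\cap a_l^{-1}E$ and $a_lE'$ have the same cardinality. So there is a permutation $\omega\mapsto\omega a_l$ of $\Omega$ such that
$$t_{\omega a_l}(x)=t_\omega(a_lx)\quad\text{for all }x\in E',$$
except for at most $\varepsilon|\Omega|$ values of $\omega$. These permutations define a right action of $\mathbb F$. Call $\omega$ \emph{good} if
\begin{equation}\label{goodomega}
t_{\omega g_\bj}(\nu)=t_\omega(g_\bj(\nu))\qquad\text{for all }\bj\text{ and all }\nu\in I.
\end{equation}
Every suffix of a word $g_\bj$ is a word of the same form, so all the intermediate points belong to $E$. Removing one letter at a time, we see that the proportion of $\omega$ which are not good is at most $2L3^L\varepsilon$.

The group $\mathbb F$ is residually finite. Hence we may replace $\Omega$ by its product with a finite quotient of $\mathbb F$, with $t_\omega$ depending only on the first factor, so that no nontrivial element $g_{\bj_1}g_{\bj_2}^{-1}g_{\bj_3}g_{\bj_4}^{-1}$ has a fixed point.

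For $b\in\{c,c'\}$, define a matrix with entries in $M_2$, rows indexed by $\Omega\times\{1,\dots,R\}$ and columns indexed by $\Omega\times I$:
$$A_b=\sum_{\omega\text{ good}}\ \sum_{r=1}^R\ \sum_{\bj}\sum_{\nu\in I}b(\nu+w(\bj)-r)\ \eta_\bj\otimes\mathbf e_{(\omega,r),(\omega g_\bj,\nu)}.$$
Here the $\mathbf e$'s are matrix units. We compute $\|A_b\|_4^4=\operatorname{tr}(A_bA_b^*)^2$, with the trace normalized on the factor $M_2$.

Suppose first that all $\omega$ are included in the sum. By the absence of fixed points, the diagonal entry of $(A_bA_b^*)^2$ at $(\omega,r)$ has trace exactly $\|f_b\|_4^4$ whenever $N+L<r<R-N-L$. The entries of $A_b$, and the number of nonzero entries in each row and column, are bounded in terms of $N$ alone. Thus every diagonal entry is $O_N(1)$, and deleting one row changes the trace by $O_N(1)$. It follows that
$$\frac{\|A_b\|_4^4}{R\,|\Omega|}=\|f_b\|_4^4+O_N\Big(\frac1R+\varepsilon\Big).$$
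By \eqref{gap}, taking $R$ large and $\varepsilon$ small, we get $\|A_{c'}\|_4\gtrsim\sqrt N\,\|A_c\|_4$.

It remains to write $A_{c'}$ as a Schur multiple of $A_c$. Attach to the column $(\omega,\nu)$ the number $y_{\omega,\nu}=t_\omega(\nu)$. Attach to the rows $(\omega,r)$ distinct powers of two $x_{\omega,r}$, all larger than every value of every $t_\omega$. Define
$$m(\xi)=(-1)^k\quad\text{if}\quad t_\omega(r+k)\le\xi-x_{\omega,r}+\tfrac12<t_\omega(r+k+1)$$
for some row $(\omega,r)$ and some $0\le k<N$, and put $m=0$ elsewhere. Each row uses its own dyadic interval, in which $m$ has $N+1$ jumps.

Consider a nonzero term of $A_c$, so that $\omega$ is good and $k=\nu+w(\bj)-r\in[0,N)$. Lemma \ref{action} gives $r+k\le g_\bj(\nu)<r+k+1$. By \eqref{goodomega} and the monotonicity of $t_\omega$,
$$t_\omega(r+k)\le y_{\omega g_\bj,\nu}<t_\omega(r+k+1).$$
So $m(x_{\omega,r}+y_{\omega g_\bj,\nu})=(-1)^k$, and the Schur multiplier of Lemma \ref{transf} maps $A_c$ to $A_{c'}$. Since $m$ is constant near each integer, that lemma completes the proof.
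\end{proof}

\subsection{Proof of Theorem C}

By duality we may assume that $p>2$. Let $m$ be the symbol of Proposition \ref{example}, and write $C_q$ for its norm on $L_q(\R;S_q)$. We have $C_2\le1$ and $C_4\gtrsim\sqrt N$. By \eqref{bourgain}, $C_q\lesssim_qN$ for all $1<q<\infty$.

If $p\ge4$, interpolation between $2$ and $p$ gives $C_p\gtrsim_pN^{1-2/p}$. If $2<p<4$, take $q>4$ and write $1/4=(1-\vartheta)/p+\vartheta/q$. Then $C_4\le C_p^{1-\vartheta}C_q^\vartheta$, so
$$C_p\gtrsim_{p,q}N^{(1/2-\vartheta)/(1-\vartheta)}.$$
The exponent tends to $1-2/p$ as $q\to\infty$. In both cases, $C_p\gtrsim_{p,\varepsilon}N^{1-2/p-\varepsilon}$ for every $\varepsilon>0$.

On the other hand, $\|m\|_{V_s(\D)}\lesssim N^{1/s}$. If every symbol in $V_s(\D)$ were bounded on $L_p(\R;S_p)$, the closed graph theorem would give $C_p\lesssim_{p,s}N^{1/s}$. Letting $N\to\infty$ would force $1-2/p\le1/s$, contrary to the hypothesis. \qed

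\medskip\noindent\textbf{Problem.} Decide whether the conclusion of Theorem C also holds when $|1/p-1/2|=1/(2s)$.

\end{document}
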